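# Propagation of smallness and observability from measurable sets for non-autonomous parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider parabolic equations with bounded lower order terms whose leading coefficients are Lipschitz in space and ½-Hölder in time. We prove Hölder propagation of smallness, at a fixed time, from any set of Hausdorff dimension greater than $n-1$. We also prove propagation of smallness from lateral Cauchy data on any set of positive measure. Observability from measurable interior and boundary sets follows, on bounded domains and, for thick sets, on manifolds with bounded geometry.

## 1. Introduction

Consider the equation
$$\partial_tu=\operatorname{div}(A(x,t)\nabla u)+\mathbf b(x,t)\cdot\nabla u+V(x,t)u.\tag{1}$$
Is the final state bounded by the size of $u$ on an arbitrary space-time set of positive measure? Is it bounded by the boundary data on an arbitrary subset of the lateral boundary of positive measure? By duality, these questions ask for null controls supported in such sets. For open sets the answer is classical [LR, FI].

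### Previous results

* **Analytic coefficients.** Both answers are positive for the heat equation and for analytic coefficients, with analytic boundary in the boundary case [AEWZ, EMZ].
* **Time-independent coefficients.** The elliptic theorem of Logunov and Malinnikova [LM] gives interior observability through spectral inequalities [BM, LBM, DLR]. For the heat equation, sets of dimension greater than $n-1$ suffice [GLMO]. Chen, Liu and Liu [CLL] proved $L^2$ observability from measurable boundary sets for the Dirichlet heat equation of a time-independent Lipschitz metric on a compact manifold.
* **Time-dependent, non-analytic coefficients.** Smallness propagates from balls [EFV], and qualitative uniqueness holds from sets of positive measure [BZ]. For the Laplacian with bounded lower order terms, one can observe on an open set over a measurable set of times [PW].

The strongest result in the last class concerns $\partial_t-\Delta+V(x,t)$. Zhu [Z] for $n=1$, and Wang and Zhang [WZ] for all $n$, proved interior observability from sets of positive measure. The paper [WZ] also treats thick sets in $\mathbb R^n$. Its central estimate, for $|E|>0$ in a bounded domain, is
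$$\|u(t)\|_2\le Ce^{C\mathcal N^{3/2}}\|u(t)\|_{L^2(E)},\qquad \mathcal N=1+\frac1\tau+\log^+\frac{\|u(t-\tau)\|_2}{\|u(t)\|_2}.\tag{2}$$

We answer both questions for the general equation (1).

### Results

Fix $\Lambda\ge1$. Let $A$ be symmetric, with
$$\Lambda^{-1}\le A\le\Lambda,\qquad |A(x,t)-A(x',t')|\le\Lambda\big(|x-x'|+|t-t'|^{1/2}\big).\tag{3}$$
A *solution* is a real function that lies in $W^{2,1}_p$ on compact subsets of its domain for all $p<\infty$ and satisfies
$$|\partial_tu-A:D^2u|\le\Lambda(|u|+|\nabla u|).$$
We write $\mathcal H^d_\infty$ for Hausdorff content, and $\Gamma=\{x_n=0\}$.

**Theorem 1.** Let $n-1<d\le n$ and $\gamma>0$. There are $C,\kappa>0$ and $\theta\in(0,1)$, depending only on $n,\Lambda,d,\gamma$, such that the following hold for every bounded solution on $B_2\times(-T,0]$ with $0<T\le1$.

(a) If $E\subset B_1$ and $\mathcal H^d_\infty(E)\ge\gamma$, then
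$$\sup_{B_1}|u(\cdot,0)|\le e^{C/T}\Big(\sup_E|u(\cdot,0)|\Big)^\theta\|u\|_\infty^{1-\theta}.$$

(b) If $0<\tau\le\kappa T$ and $J\subset(B_1\cap\Gamma)\times(-\tau,0)$ has measure at least $\gamma\tau$, then
$$\sup_{B_1}|u(\cdot,0)|\le e^{C/\tau}\int_J(|u|+|\partial_nu|)+e^{-\kappa/\tau}\|u\|_\infty.$$

Now let $\Omega$ be either a bounded $C^{1,1}$ domain in $\mathbb R^n$, or a connected $n$-manifold with bounded geometry and possibly empty boundary, in the sense of [AGN, §2.3]. Split $\partial\Omega$ into disjoint open and closed parts $\partial_D$ and $\partial_R$, and impose
$$u=0\ \text{ on }\partial_D,\qquad A\nabla u\cdot\mathbf n+\beta u=0\ \text{ on }\partial_R.$$
Assume that $A$ satisfies (3), with the spatial Lipschitz bound understood covariantly. Assume that $\beta$ satisfies the same continuity bound, and that $|\mathbf b|,|V|,|\beta|\le\Lambda$. Put $\mathcal Bu=\partial_{\mathbf n}u$ on $\partial_D$ and $\mathcal Bu=u$ on $\partial_R$.

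Fix $R,\gamma>0$. A Borel set $E$ is *thick* for a measure $\mu$ if $\mu(E\cap B(x,R))\ge\gamma$ for all $x\in\Omega$. For the surface measure of $\partial\Omega$, this is the finite width and density hypothesis of the Poincaré inequality in [AGN, §3].

**Theorem 2.** Let $n-1<d\le n$, and let $\mu$ be a Borel measure on $\Omega$ with $\mu(B(x,r))\le\Lambda r^d$ for $r\le1$, for example the volume. Let $I\subset(0,T)$ have positive measure, and let $1\le p\le2$. Every energy solution of (1) on $\Omega\times(0,T)$ satisfies the following, with constants independent of $u$.

(a) If $E$ is thick for $\mu$, then for $0<\tau\le\min(1,t)$,
$$\|u(t)\|_2\le e^{C/\tau}\,\|u(t)\|_{L^p(E,\mu)}^{\theta}\,\|u(t-\tau)\|_2^{1-\theta}.$$
Here $C$ and $\theta\in(0,1)$ depend only on $\Omega,\Lambda,d,R,\gamma$.

(b) If $D\subset\Omega\times(0,T)$ is Borel and its slices $D_t$, $t\in I$, are thick for $\mu$, then
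$$\|u(T)\|_2\le C\|u\|_{L^p(D,\,d\mu\,dt)}.$$

(c) If $J\subset\partial\Omega\times(0,T)$ is Borel and its slices $J_t$, $t\in I$, are thick for surface measure, then
$$\|u(T)\|_2\le C\|\mathcal Bu\|_{L^p(J)}.$$

When $\Omega$ is bounded, Fubini's theorem shows that **(b) and (c) hold for every $D$ and every $J$ of positive measure**. By the usual duality argument [AEWZ], the case $p=1$ gives bounded null controls for the adjoint equation.

To my knowledge, the following points are new.

1. The leading coefficients may depend on space and time without being analytic, and a bounded drift is allowed.
2. Part (c) is new already for $\partial_t-\Delta+V(x,t)$ in a ball. In the Dirichlet setting of [CLL] on bounded domains, it improves the observation from $L^2$ to $L^1$.
3. Part (a) replaces the exponent $3/2$ in (2) by $1$. This is optimal, as the heat kernel on $\mathbb R^n$ with $E=\{|x|>1\}$ shows.
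4. Observation sets of any dimension $d>n-1$ are allowed for these equations. This is optimal too: take $u=x_n$ and $E=\Gamma\cap B_1$.

The constants come from compactness and are not explicit.

### Method

We follow the scheme by which Ammann, Große and Nistor prove their Poincaré inequality [AGN, §3]. They obtain by compactness a local inequality that is uniform over all observation sets of a given size. They apply it to overlaps in a uniform cover, follow chains of bounded length to the observed set, and sum. The scheme uses no spectral theory, so it tolerates time-dependent coefficients.

The difficulty here is that solutions of unbounded frequency do not form a compact family. We therefore take limits of $N^{-1}\log|u|$, where $N$ bounds the frequency. These are relaxed limits as in [BP], and they satisfy exactly the Gaussian log-convexity of [Po, EFV]. We deduce that the frequency contracts on average under subdivision. The induction on scales is inspired by [LM], and Lemma 6 is a parabolic analogue of Logunov's simplex lemma [Lo].

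We use the following standard facts [LSU, Li]:

* the comparison principle for strong solutions;
* spatial analyticity of solutions of constant coefficient equations;
* local $W^{2,1}_p$ regularity of energy solutions for $t>0$, up to the boundary;
* the *interior estimate*: the Hölder norms of a solution and its gradient on $B_{1/2}\times(-\frac14,0]$ are bounded by $C$ times its $L^2$ norm on $B_1\times(-1,0]$.

**In §§2–5 time is reversed**, so that $|\partial_tu+A:D^2u|\le\Lambda(|u|+|\nabla u|)$ on $B_2\times[0,T)$.

## 2. Logarithmic profiles

Put $s_*=1/(16n\Lambda)$. Let $h=h_k\to0$ and $\varepsilon=\varepsilon_k\to0$. Consider functions $v=v_k$ on $B_{10}\times[0,s_*)$, with the regularity of solutions, and symmetric matrices $a=a_k$ such that
$$\begin{gathered}|h\partial_sv+h^2a:D^2v|\le\varepsilon h(|v|+h|\nabla v|),\\ |a-\mathrm{Id}|\le\varepsilon,\qquad |a(y,s)-a(y',s')|\le\varepsilon\big(|y-y'|+\sqrt{h|s-s'|}\big),\\ |v|\le e^{1/h},\qquad \max_{\overline B_{1/2}}|v(\cdot,0)|\ge1.\end{gathered}\tag{4}$$
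Pass to a subsequence such that $h_k\log\sup_U|v_k|$ converges in $[-\infty,1]$ for each $U$ in a countable base of the topology of $B_{10}\times[0,s_*)$. The *profile* is
$$\varphi(z)=\inf_{U\ni z}\lim_k h_k\log\sup_U|v_k|.$$
It is upper semicontinuous and at most $1$. Every further subsequence has the same profile.

After rescaling, the interior estimate applies on the cylinders $B_h(y)\times[s,s+h)$. Hence, for compact $K$,
$$\limsup_k h_k\log\max_K(|v_k|+|\nabla v_k|)\le\max_K\varphi.\tag{5}$$

**Lemma 3.** Let $\mathcal O\Subset B_{10}$ be open and $0\le s_1<s_2<s_*$. Put
$$Z=\overline{\mathcal O}\times[s_1,s_2],\qquad \Sigma=(\partial\mathcal O\times[s_1,s_2])\cup(\overline{\mathcal O}\times\{s_2\}).$$
Let $x\in\mathbb R^n$ and $\sigma=s+\alpha$, where $s_1+\alpha>0$.

(a) For $\psi=|y-x|^2/(4\sigma)$ we have $\max_Z(\varphi-\psi)=\max_\Sigma(\varphi-\psi)$.

(b) For $\psi=|y-x|^2/(8\sigma)+m\log\sigma$ with $m\in\mathbb R$, we have $\max_Z(\varphi-\psi)\le\max\{\max_\Sigma(\varphi-\psi),\Theta\}$, where
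$$\Theta=\liminf_k\max_{\overline{\mathcal O}}\big(h_k\log|v_k|-\psi\big)(\cdot,s_1).$$
In particular, by (5), $\varphi-\psi$ attains its maximum over $Z$ on $\Sigma\cup(\overline{\mathcal O}\times\{s_1\})$.

*Proof.* (a) Write the inequality in (4) as a linear equation $\mathcal Lv=0$. Since $\psi_s+|\nabla\psi|^2=0$, for $\delta>0$ we have
$$\mathcal Le^{(\psi-\delta s)/h}=(-\delta+o(1))e^{(\psi-\delta s)/h}.$$
By comparison, $|v|e^{-(\psi-\delta s)/h}$ attains its maximum over $Z$ on $\Sigma$ for large $k$. Let $k\to\infty$ using (5), and then $\delta\to0$. To include points with $s=s_1>0$, apply this with $s_1'\uparrow s_1$ and use upper semicontinuity.

(b) Pass to a subsequence realizing $\Theta$. Fix $\delta>0$ and set
$$\tilde\psi=\psi-\delta(\log\sigma)^2,\quad z=y-x,\quad \bar a=a(\cdot,s_1),\quad P=h\partial_s+h^2\operatorname{div}(\bar a\nabla\,\cdot).$$
Let $w\in W^{2,1}_2$ vanish near $\Sigma$. Direct computation gives
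$$\sigma e^{-\tilde\psi/h}P(e^{\tilde\psi/h}w)=h\mathcal Tw+\mathcal Sw+O(\varepsilon h)w,$$
where
$$\mathcal T=\sigma\partial_s+\xi\cdot\nabla+\tfrac n4,\qquad \mathcal S=\sigma h^2\operatorname{div}(\bar a\nabla\,\cdot)+Y,$$
$$\xi=\tfrac12\bar az,\qquad Y=\frac g\sigma+m-2\delta\log\sigma,\qquad g=\frac{\bar az\cdot z-2|z|^2}{16}.$$
Work in $L^2(Z,dy\,ds/\sigma)$, and put $\|w\|_*=\|w\|+\|h\nabla w\|+\|h^2D^2w\|$. Let
$$\mathcal E=\iint\Big(\sigma h^2\bar a\nabla w\cdot\nabla w+\frac g\sigma w^2\Big)\frac{dy\,ds}\sigma.$$
Integration by parts in $s$ gives
$$2\langle\sigma w_s,\mathcal Sw\rangle=\mathcal E+2\delta\|w\|^2+\int_{s=s_1}\big(\sigma h^2\bar a\nabla w\cdot\nabla w-Yw^2\big)\,dy.$$
We have $D\xi=\frac12\mathrm{Id}+O(\varepsilon)$, $\nabla\bar a=O(\varepsilon)$ and $\xi\cdot\nabla g=g+O(\varepsilon)$. So integration by parts in $y$ gives
$$2\langle\xi\cdot\nabla w+\tfrac n4w,\mathcal Sw\rangle=-\mathcal E+O(\varepsilon)\|w\|_*^2.$$
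The gradient term at $s_1$ is nonnegative. Therefore
$$\|h\mathcal Tw+\mathcal Sw\|^2\ge\|\mathcal Sw\|^2+2\delta h\|w\|^2-C\varepsilon h\|w\|_*^2-Ch\|w(s_1)\|_2^2.$$
Ellipticity gives $\|w\|_*\le C(\|\mathcal Sw\|+\|w\|)$. For large $k$ we conclude that
$$h\|w\|_*^2\le C\|e^{-\tilde\psi/h}P(e^{\tilde\psi/h}w)\|^2+C\|w(s_1)\|_2^2,\tag{6}$$
with $C$ independent of $k$.

Let $\Sigma'$ be a compact neighbourhood of $\Sigma$ in $Z$. Choose a cutoff $\chi$ that vanishes near $\Sigma$ and equals $1$ off $\Sigma'$. Since $|a-\bar a|\le\varepsilon\sqrt h$,
$$|P(\chi v)|\le C\varepsilon\sqrt h\sum_{j=0}^2h^j|D^j(\chi v)|+C\,1_{\Sigma'}(|v|+|\nabla v|).$$
Take $w=e^{-\tilde\psi/h}\chi v$ in (6). The sum contributes $C\varepsilon^2h\|w\|_*^2$, which is absorbed. By (5) and the interior estimate,
$$\varphi-\psi\le\max\{\max_{\Sigma'}(\varphi-\psi),\Theta\}+O(\delta)$$
on $(\mathcal O\times(s_1,s_2))\setminus\Sigma'$. Shrink $\Sigma'$ to $\Sigma$ and let $\delta\to0$.

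It remains to treat points $(y,s_1)$ with $y\in\mathcal O$. Apply (a) on $B_\rho(y)$, with centre $y$ and with $\sigma$ running from $\rho^3$ to $2\rho^3$. This gives
$$\varphi(y,s_1)\le\max\Big\{1-\frac1{8\rho},\ \max_{\overline B_\rho(y)}\varphi(\cdot,s_1+\rho^3)\Big\}.$$
Let $\rho\to0$. ∎

**Lemma 4.** For every $s_1\in[0,s_*)$ and every open $U\subset B_{10}$,
$$\liminf_kh_k\log\sup_U|v_k(\cdot,s_1)|\ge\sup_U\varphi(\cdot,s_1).$$

*Proof.* Take $x\in U$ with $\varphi(x,s_1)>-\infty$, and a ball $\mathcal O\Subset U$ centred at $x$. Let $\psi=|y-x|^2/(8\sigma)+m\log(\sigma/\sigma(s_1))$. Choose $\alpha$ and $s_2$ so that $\sigma$ is very small on $[s_1,s_2]$, and then choose $m$ large. Then $\varphi-\psi<\varphi(x,s_1)$ on $\Sigma$. Lemma 3(b) gives $\Theta\ge\varphi(x,s_1)$, and $\psi(\cdot,s_1)\ge0$. ∎

### The frequency of a profile

By (5), $\varphi(x_*,0)\ge0$ for some $x_*\in\overline B_{1/2}$. Lemma 3(a) on $B_{1/2}(x_*)$, with centre $x_*$ and $\sigma<1/16$, shows that $\max_{\overline B_1}\varphi(\cdot,s)\ge0$ for all $s<s_*$. For $x\in\overline B_1$ and $0<\lambda\le50$, define
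$$W(x,s,\lambda)=\max_{y\in\overline B_9}\Big(\varphi(y,s)-\frac{|y-x|^2}\lambda\Big)\in[-4/\lambda,1].$$
It is nondecreasing in $\lambda$. On $\partial B_9$ the maximized expression is at most $1-64/\lambda<-8/\lambda$. So the lateral boundary plays no role in Lemma 3 on time intervals where $\lambda$ varies by at most a factor $2$. It follows that
$$\begin{aligned}&W(x,s,4(s+\alpha))\ \text{ is nondecreasing in }s,\\ &W(x,s,8(s+\alpha))\ \text{ is convex in }\log(s+\alpha).\end{aligned}\tag{7}$$

For $X=(x,t)\in\overline B_1\times[0,s_*/2]$ and $0<\sigma<s_*/2$, put
$$G_X(\sigma)=W(x,t+\sigma,8\sigma).$$
By (7), $G_X$ is nondecreasing and convex in $\log\sigma$. Its right derivative with respect to $\log\sigma$ is the *frequency* $\nu_X(\sigma)$, which is nondecreasing. Since $-1/(2\sigma)\le G_X(\sigma)\le1$,
$$0\le\nu_X(\sigma)\le\nu_*\qquad\text{for }\sigma\le\sigma_0:=s_*/8,$$
where $\nu_*\ge1$ depends only on $n$ and $\Lambda$.

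**Lemma 5.** The following hold whenever the quantities are defined.

(i) $\varphi(y,s)\le G_X(\sigma)+|y-x|^2/(4\sigma)$ for $y\in\overline B_9$ and $t\le s\le t+\sigma$.

(ii) $G_X(\sigma)\le G_{X'}(\sigma+|t-t'|+\delta)+|x-x'|^2/(4\delta)$ for $\delta>0$. In particular, $G_X(\sigma)$ is continuous in $X$.

(iii) For $\alpha>0$, the function $F(s)=W(x,t+s,8(s+\alpha))$ is convex in $\log(s+\alpha)$ for $s\ge0$. Moreover $G_X(s)\le F(s)\le G_X(s+2\alpha)$ for $s>0$.

(iv) If $\nu_X(5\sigma)\le\eta$, there is $y$ with $|y-x|^2\le64\eta\sigma$ and $\varphi(y,t)\ge G_X(\sigma)-2\eta$.

*Proof.* By (7), $W(x,s,\lambda)\le W(x,s+\delta,\lambda+4\delta)$ for $\delta\ge0$. Together with (7), this gives (i) and (iii). For (ii), use also
$$\frac{|y-x'|^2}{\lambda+4\delta}\le\frac{|y-x|^2}\lambda+\frac{|x-x'|^2}{4\delta}.$$
For (iv), take $\alpha=\sigma$ in (iii). Then
$$F(0)\ge2F(\sigma)-F(3\sigma)\ge2G_X(\sigma)-G_X(5\sigma)\ge G_X(\sigma)-2\eta.$$
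By (i) with $4\sigma$ in place of $\sigma$, a maximizer $y$ for $F(0)$ satisfies
$$G_X(\sigma)-2\eta+\frac{|y-x|^2}{8\sigma}\le\varphi(y,t)\le G_X(\sigma)+2\eta+\frac{|y-x|^2}{16\sigma}.\qquad∎$$

## 3. Points of positive frequency are rare

In Lemmas 6 and 7 we write $G_x,\nu_x$ for $X=(x,0)$. Their constants do not depend on the profile.

**Lemma 6.** For $\eta,w\in(0,1)$ there is $S>1$ with the following property. Suppose that $Sr^2\le\sigma_0$, that $E\subset\overline B_1$ has diameter at most $r$, and that
$$\nu_x(r^2)\ge\eta,\qquad \nu_x(Sr^2)\le\nu_x(r^2)+1/S\qquad\text{for all }x\in E.$$
Then the convex hull of $E$ contains no closed ball of radius $wr$.

*Proof.* Suppose it does. Translate the centre of the ball to $0$ and rescale parabolically so that $r=1$. Lemma 5 is invariant under this change. Below, $o(1)$ refers to $S\to\infty$ and depends only on $\eta,w,\nu_*$.

For $x\in E$, the function $G_x$ is within $(\log S)/S$ of an affine function of $\log s$ on $[1,S]$. Lemma 5(ii) with $\delta=\sqrt s$ gives
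$$|G_x(s)-G_{x'}(s)|\le(\nu_*+1)/\sqrt s\qquad(x,x'\in E\cup\{0\},\ 1\le s\le S/2).\tag{8}$$
Thus these affine functions agree up to $o(1)$ on $[\sqrt S,S/2]$, and hence on $[1,S]$. So there is one function $\ell(s)=m\log s+\text{const}$, with $\eta\le m\le\nu_*$, such that $G_x=\ell+o(1)$ on $[1,S]$ for all $x\in E$.

Let $\alpha=1/\eta$ and $F(s)=W(0,s,8(s+\alpha))$. By (8) and Lemma 5(iii), $F(s)-\ell(s+\alpha)=o(1)$ on $[\sqrt S,S/4]$. This difference is convex in $\log(s+\alpha)$, so it is at least $-o(1)$ on $[1,\sqrt S]$.

Fix $s\ge3\alpha$ independent of $S$, and let $y$ be a maximizer for $F(s)$. Then
$$\varphi(y,s)\ge\ell(s+\alpha)+\frac{|y|^2}{8(s+\alpha)}-o(1).\tag{9}$$
Lemma 5(i) gives $\varphi(y,s)\le G_0(4s)+|y|^2/(16s)$. With (8) and (9), this yields $|y|\le C\sqrt s$, where $C=C(\nu_*)$.

Choose $x\in E$ with $x\cdot y\ge w|y|$. Since $|x|\le1$, the definition of $G_x$ gives
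$$\varphi(y,s)\le\ell(s)+\frac{|y|^2-2w|y|+1}{8s}+o(1).$$
Comparing with (9), we obtain
$$\frac1{2s}\le m\log\Big(1+\frac\alpha s\Big)\le\frac{|y|}{4s}\Big(\frac{\alpha|y|}{2s}-w\Big)+\frac1{8s}+o(1).$$
Take $s$ so large that $C\alpha/(2\sqrt s)\le w$. For large $S$ this is a contradiction. ∎

**Lemma 7.** Let $\eta,\delta\in(0,1)$ and $\rho^2\le\sigma_0$. The set $\{x\in\overline B_1:\nu_x(\rho^2)\ge\eta\}$ can be covered by $C\rho^{-(n-1+\delta)}$ sets of diameter at most $\rho$, where $C=C(n,\Lambda,\eta,\delta)$.

*Proof.* We use the counting argument of [CN]. By John's theorem, a set $E$ as in Lemma 6 lies in a slab of width $C_nwr$. So it is covered by $C_nw^{1-n}$ sets of diameter at most $wr$. Fix $w$ so small that this number is at most $w^{-(n-1+\delta/2)}$, and take $S$ from Lemma 6.

Consider the scales $r_j=w^j\ge\rho$, $j\ge0$. Call $j$ *bad* for $x$ if $Sr_j^2>\sigma_0$ or $\nu_x(Sr_j^2)>\nu_x(r_j^2)+1/S$. Since $\nu_x$ is monotone and bounded, each $x$ has at most $j_0$ bad indices, with $j_0$ independent of $x$ and $\rho$.

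Group the points by their set of bad indices. There are at most $C(1+|\log\rho|)^{j_0}$ groups. Cover each group scale by scale. A good index multiplies the number of sets by at most $w^{-(n-1+\delta/2)}$, and a bad index by at most $C_nw^{-n}$. So each group needs at most $C\rho^{-(n-1+\delta/2)}$ sets. ∎

**Lemma 8.** Let $\Pi$ be a hyperplane and $\eta>0$. For $0<\sigma\le\sigma_0$ put
$$Z_\sigma=\{X\in(\Pi\cap\overline B_1)\times[0,s_*/2]:G_X(e\sigma)-G_X(\sigma)\ge\eta\}.$$
These sets are compact, and their measure in $\Pi\times\mathbb R$ tends to $0$ with $\sigma$. At the other points of $(\Pi\cap\overline B_1)\times[0,s_*/2]$ we have $\nu_X(\sigma)<\eta$.

*Proof.* Compactness follows from Lemma 5(ii), and the last claim from convexity. As $\sigma\downarrow0$, the sets decrease to $Z_0=\{X:\nu_X(0+)\ge\eta\}$. Suppose $|Z_0|>0$, and let $X_0\in Z_0$ be a density point with respect to parabolic cylinders.

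Move $X_0$ to the origin, dilate parabolically by $1/\rho$ with $\rho$ small, and subtract a constant from $\varphi$ so that $G_0(1)=0$. We claim that
$$\varphi\to-\infty\ \text{ uniformly on compact subsets of }\Pi\times(0,\infty),\quad\text{as }\rho\to0.\tag{10}$$
Fix a compact set and a small $\sigma$. For small $\rho$, each $(y,s)$ in that set admits $X=(x,t)\in Z_0$ with $|x-y|^2\le\sigma$ and $s-\sigma\le t\le s$, by density. By Lemma 5(i),
$$\varphi(y,s)\le G_X(\sigma)+\tfrac14\le G_X(1)+\eta\log\sigma+\tfrac14.$$
By Lemma 5(ii), $G_X(1)$ is bounded above independently of $\rho$ and $\sigma$. This proves (10).

Lemma 5(i) also gives $\varphi(y,s)\le3\nu_*+|y|^2/32$ for $0\le s\le8$. A maximizer $y_*$ for $G_0(1)$ has $\varphi(y_*,1)=|y_*|^2/8$, so $|y_*|^2\le32\nu_*$. Let $\mathbf e$ be a unit normal to $\Pi$ with $y_*\cdot\mathbf e\ge0$, and put
$$\psi=\frac{|y+\mathbf e|^2}{8s}+m\log s.$$
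Then $(\varphi-\psi)(y_*,1)\ge-C_*$, with $C_*$ depending only on $\nu_*$. For $y\cdot\mathbf e\ge0$ and $0<s\le2$,
$$\varphi-\psi\le3\nu_*-\frac{|y|^2}{32}-\frac1{8s}-m\log s.$$
Consider the cylinder $\{|y|\le R,\ y\cdot\mathbf e\ge0\}\times[s_1,2]$. We make $\varphi-\psi<-C_*$ on its whole boundary by choosing, in this order:

1. $m$ large, for the face $s=2$;
2. $s_1<1$ small, for the face $s=s_1$;
3. $R>\sqrt{32\nu_*}$ large, for the face $|y|=R$;
4. $\rho$ small, for the face on $\Pi$, using (10).

This contradicts Lemma 3(b). ∎

## 4. The frequency contracts on average

Put $L=40n\Lambda$ and $Q=[-\frac12,\frac12]^n$. For a cube $q=x_q+rQ$, let $M(q,t)=\max_q|u(\cdot,t)|$.

A *labelled cube* is a triple $\mathbf q=(q,t,N)$ with $N\ge1$ and $M(q,t)>0$, such that $u$ is a solution on $B_{Lr}(x_q)\times[t,t+r^2/N)$ and satisfies $|u|\le e^NM(q,t)$ there. We call $N$ its label. If $x_q\in\Gamma$, its *box* is
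$$\mathcal R(\mathbf q)=(q\cap\Gamma)\times[t,t+r^2/(2N)],$$
with *base point* $(x_q,t)$.

**Proposition 9.** There are $\omega,C>0$ and $r_0\in(0,1)$, depending only on $n,\Lambda,d$, with the following property. Let $\mathbf q$ be a labelled cube of side $r\le r_0$. In each case below there is a finite family of labelled cubes $\mathbf q'=(q',t',N')$, the *children*, with sides $r'\le r$ and
$$M(q',t')\ge e^{-CN}M(q,t).\tag{11}$$

(a) The children have $t'=t$, and
$$\sum N'^{\,\omega}r'^{\,d}\le\tfrac12N^\omega r^d,\qquad |u(\cdot,t)|\ge e^{-CN}M(q,t)\ \text{ on }q\setminus\textstyle\bigcup q'.$$

(b) If $x_q\in\Gamma$, the children are centred on $\Gamma$, and
$$\sum N'|\mathcal R(\mathbf q')|\le\tfrac12N|\mathcal R(\mathbf q)|,\qquad |u|+r|\partial_nu|\ge e^{-CN}M(q,t)\ \text{ on }\mathcal R(\mathbf q)\setminus\textstyle\bigcup\mathcal R(\mathbf q').$$

*Proof.* Write $d=n-1+3\delta$. Put $C_0=20L^4$ and $C_1=C_0\nu_*$. Define $\omega$ by $C_1^\omega=K^\delta$, where $K=K(n,\Lambda,d)$ is a large integer specified below.

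Suppose (a) or (b) fails. Then for each $k$ there is a counterexample $u_k$, $(q_k,t_k,N_k)$ with side $r_k\le1/k$ and constant $C=k$. Let $x_k$ be the centre of $q_k$ and $M_k=M(q_k,t_k)$. We may assume that $A_k(x_k,t_k)\to A_\infty$ and $N_k\to N_\infty\in[1,\infty]$. It suffices to construct children, for large $k$ in a subsequence, with a constant $C$ independent of $k$.

**Case 1: $N_\infty=\infty$.** Let $\mathsf B=(A_\infty/s_*)^{1/2}$. Its eigenvalues lie in $[4\sqrt n,4\sqrt n\Lambda]$. Put
$$\Psi_k(y,s)=\Big(x_k+r_k\mathsf By,\ t_k+\frac{r_k^2s}{s_*N_k}\Big),\qquad v_k=\frac{u_k\circ\Psi_k}{M_k},\qquad h_k=\frac1{N_k}.$$
Then (4) holds with $\varepsilon_k=O(r_k+|A_k(x_k,t_k)-A_\infty|)$. Let $\varphi$ be the profile of a subsequence.

*Claim.* Let $\eta>0$, $L\rho\le8$, $\rho^2/\eta\le\sigma_0$ and $\nu_X(\rho^2/\eta)\le\eta$. For large $k$, the cube of side $\rho r_k$ with centre and time $\Psi_k(X)$ admits the label $C_0\eta N_k$, and (11) holds with $C$ independent of $k$.

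To prove this, put $\sigma=\rho^2/(64L^2\eta)$. In the variable $y$, the interior of the cube contains $\overline B_{\rho/L}(x)$. By Lemmas 5(iv) and 4, the maximum of $|v_k(\cdot,t)|$ on the cube is at least
$$\exp\big(N_k(G_X(\sigma)-2\eta-o(1))\big).$$
The cylinder in the definition of the label lies in $\overline B_{L\rho}(x)\times[t,t+\sigma]$. There, by Lemma 5(i) and (5),
$$|v_k|\le\exp\big(N_k(G_X(\sigma)+16L^4\eta+o(1))\big).$$
The claim follows. With $\eta=\nu_*$, it shows that the label $C_1N_k$ is always available for small $\rho$.

For (a), define $\eta$ by $C_0\eta=C_1^{-2/\delta}$, and split $q_k$ into $K^n$ equal cubes, so that $\rho=1/K$. By Lemma 7, at most $C_2K^{n-1+\delta}$ of their centres have $\nu_x(\rho^2/\eta)>\eta$, where $C_2=C_2(n,\Lambda,d)$. Give those cubes the label $C_1N_k$, and the others the label $C_0\eta N_k$. Then
$$\sum\Big(\frac{N'}{N_k}\Big)^\omega K^{-d}\le K^{n-d}K^{-2}+C_2K^{n-1+\delta-d}K^\delta\le K^{-1}+C_2K^{-\delta}.$$
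This is at most $\frac12$ for $K$ large in terms of $n,\Lambda,d$ only. The children cover $q_k$, so (a) holds.

For (b), take instead $C_0\eta=\frac18$, and apply Lemma 8 with $\Pi=\mathsf B^{-1}\Gamma$. In the variables $(y,s)$, the box of $q_k$ is a fixed set $\mathcal R_0\subset(\Pi\cap B_1)\times[0,s_*/2]$. A box of side $\rho r_k$ whose label is a fixed multiple of $N_k$ also has a shape independent of $k$.

Fix $\sigma$ so that some neighbourhood $\mathcal U$ of $Z_\sigma$ in $\Pi\times\mathbb R$ has measure at most $|\mathcal R_0|/(8C_1)$. For small $\rho$, cover $\mathcal R_0$ by a grid of boxes of the shape belonging to the label $N_k/8$, with base points in $\mathcal R_0$ and total measure at most $2|\mathcal R_0|$.

By the claim, this label is valid when the base point is outside $Z_\sigma$. The remaining boxes lie in $\mathcal U$. Cover the part of each that lies in $\mathcal R_0$ by the shorter boxes of label $C_1N_k$, based in $\mathcal R_0$, with at most twice its measure. Then
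$$\sum\frac{N'}{N_k}|\mathcal R'|\le\tfrac14|\mathcal R_0|+2C_1|\mathcal U|\le\tfrac12|\mathcal R_0|.$$
The boxes of the children cover $\mathcal R_0$, so (b) holds.

**Case 2: $N_\infty<\infty$.** By the interior estimate, a subsequence of
$$u_k(x_k+r_ky,\ t_k+r_k^2s/N_k)/M_k$$
converges, with gradients, locally uniformly on $B_L\times[0,1)$. The limit $U$ satisfies
$$N_\infty\partial_sU+A_\infty:D^2U=0,\qquad |U|\le e^{N_\infty},\qquad \max_Q|U(\cdot,0)|=1.$$
It is smooth and spatially analytic, up to $s=0$.

No slice $U(\cdot,s_1)$ vanishes identically. Indeed, if one did, comparison on $[-l,l]^n\times[0,s_1]$, with $l=L/(2\sqrt n)$, would give
$$|U|\le e^{N_\infty(1-l)}\sum_{i,\pm}e^{N_\infty(\pm y_i+\Lambda(s_1-s))}.$$
The right side is less than $1$ on $Q\times\{0\}$.

By compactness, the spatial vanishing order of $U$ on $Q\times[0,\frac12]$ is at most some $j$. Uniformly for $(x,t)$ in this set, Taylor's formula gives
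$$U(x+\rho y,t+\rho^2s)=P(y,s)+O(\rho^{j+1})\quad\text{on }B_L\times[0,1].$$
Here $P$ is a polynomial solution of parabolic degree at most $j$, with $\max_Q|P(\cdot,0)|\ge c\rho^j$. On the finite-dimensional space of such polynomial solutions, $\max_Q|P(\cdot,0)|$ is a norm. So there is an integer $\bar N\ge\sup_kN_k$ such that, for all small $\rho$ and all these $(x,t)$,
$$\sup_{B_{L\rho}(x)\times[t,t+\rho^2]}|U|\le e^{\bar N-1}\max_{x+\rho Q}|U(\cdot,t)|.$$
Hence any fixed finite family of such small cubes admits the label $\bar N$ for large $k$, and satisfies (11).

For (a), the zero set of $U(\cdot,0)$ lies in countably many smooth hypersurfaces, because the vanishing order is finite. Since $d>n-1$, its part in $Q$ is covered by the interiors of finitely many small cubes, centred in $Q$, whose sides satisfy $\bar N^\omega\sum\rho_i^d\le\frac12$. These are the children. On the rest of $Q$, $|U(\cdot,0)|$ has a positive lower bound. This gives (a).

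For (b), let $Z=\{U=\partial_nU=0\}\cap((Q\cap\Gamma)\times[0,\frac12])$. At almost every point of $Z$, all derivatives of $U$ and $\partial_nU$ in $(y_1,\dots,y_{n-1},s)$ vanish. The equation then forces all derivatives of $U$ to vanish there, which is impossible. So $Z$ is a compact null set.

Tile $(Q\cap\Gamma)\times[0,\frac12]$ by closed cells of side $\rho$ and duration $\rho^2/(2\bar N)$, with $1/\rho\in\mathbb N$. The cells meeting $Z$ have total measure tending to $0$ with $\rho$. Each lies in a box of label $\bar N$ whose measure is at most $\bar N$ times larger. Take these boxes as children, with $\rho$ small. On the other cells, $|U|+|\partial_nU|$ has a positive lower bound. This gives (b). ∎

## 5. Proof of Theorem 1

**Sublevel sets.** We claim that for a labelled cube of side $r\le r_0$ and any $\lambda\ge1$,
$$\mathcal H^d_\infty\{x\in q:|u(x,t)|<e^{-C\lambda N}M(q,t)\}\le C\lambda^{-\omega}r^d.\tag{12}$$
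If $x_q\in\Gamma$, then also
$$\big|\{|u|+|\partial_nu|<e^{-C\lambda N}M(q,t)\}\cap\mathcal R(\mathbf q)\big|\le4\lambda^{-1}|\mathcal R(\mathbf q)|.\tag{13}$$

Iterate Proposition 9(a). Generation $j$ satisfies $\sum N'^{\,\omega}r'^{\,d}\le2^{-j}N^\omega r^d$. Call a cube of generation $j$ *heavy* if its label exceeds $\lambda2^{-j/(2\omega)}N$. Summing over the heavy cubes of all generations,
$$\sum r'^{\,d}\le\sum_j2^{-j/2}\lambda^{-\omega}r^d\le4\lambda^{-\omega}r^d.$$
Let $x\in q$ lie in no heavy cube. Starting from $q$, pass to a child containing $x$ for as long as possible. The process stops, because labels are at least $1$. The labels along the way sum to at most $C\lambda N$. So (11) and the last assertion of Proposition 9(a) give $|u(x,t)|\ge e^{-C\lambda N}M(q,t)$. This proves (12).

The same argument with boxes, Proposition 9(b) and $\omega=1$ proves (13).

**Part (a).** Normalize $\|u\|_\infty=1$ and write $M(q)=M(q,0)$. Fix $r=\min(r_0,1/(2L))$. Let $\mathcal Q$ be the family of cubes of side $r$, with centres in $\frac r2\mathbb Z^n$, that meet $B_1$.

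If $q\in\mathcal Q$ and $M(q)>0$, then $N=1/T+\log(1/M(q))$ is a label. Let $E'\subset q$ have content at least $\gamma'$. By (12) with $\lambda$ large,
$$\sup_{E'}|u(\cdot,0)|\ge e^{-CN}M(q)=e^{-C/T}M(q)^{1+C},\tag{14}$$
where $C$ depends also on $\gamma'$.

Any two cubes of $\mathcal Q$ are joined by a chain of bounded length in which consecutive cubes share half their volume. Applying (14) to these overlaps gives
$$M(q)\ge e^{-C_3/T}\Big(\sup_{B_1}|u(\cdot,0)|\Big)^{C_3}\qquad\text{for all }q\in\mathcal Q.\tag{15}$$
Some $q\in\mathcal Q$ has $\mathcal H^d_\infty(E\cap q)\ge c\gamma$. Now (14) and (15) give (a).

**Part (b).** We may assume $\sup_{B_1}|u(\cdot,0)|>e^{-\kappa/\tau}$. By (15) and $\tau\le\kappa T$, every $q\in\mathcal Q$ has $M(q)\ge e^{-2C_3\kappa/\tau}$. For small $\kappa$, the number $N=r^2/(2\tau)$ is therefore a label for all these cubes, and $M(q)\ge e^{-N}$.

The boxes of the cubes centred on $\Gamma$ have duration $\tau$ and cover $J$. One of them, $\mathcal R$, has $|J\cap\mathcal R|\ge c\gamma|\mathcal R|$. By (13) with $\lambda$ large, $|u|+|\partial_nu|\ge e^{-CN}$ on at least half of $J\cap\mathcal R$. Hence
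$$\int_J(|u|+|\partial_nu|)\ge e^{-C/\tau}\ge e^{-C/\tau}\sup_{B_1}|u(\cdot,0)|.\qquad∎$$

## 6. Proof of Theorem 2

We return to forward time. The energy inequality gives $\|u(t)\|_2\le e^{C(t-s)}\|u(s)\|_2$ for $s\le t$.

### Step 1. Uniform charts

In interior charts of a fixed size, $u$ is a solution in the sense of §1, with a uniform constant in place of $\Lambda$. Near the boundary we reduce to the same situation by a parabolic version of the reflection used in [BM].

In a chart that flattens the boundary, let $(a^{ij})$ be the leading matrix. On $x_n=0$, put $\zeta^j=a^{jn}/a^{nn}$ for $j<n$. The Robin condition reads
$$\partial_nu+\zeta\cdot\nabla'u=\zeta_0u.$$
In the Dirichlet case set $\zeta_0=0$. The functions $\zeta,\zeta_0$ of $(x',t)$ are bounded and *parabolically Lipschitz*, meaning that they satisfy a continuity bound as in (3). Extend them to $\mathbb R^{n-1}\times\mathbb R$ with the same properties.

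For such a function $f$, let $f_\epsilon$ be its mollification at scale $\epsilon$ in $x'$ and $\epsilon^2$ in $t$. Put $f^\sharp(y,t)=y_nf_{y_n}(y',t)$. For $0<y_n\le1$,
$$|\nabla f^\sharp|+|D^2f^\sharp|+|\partial_tf^\sharp|+y_n|\partial_t\nabla f^\sharp|\le C.$$
So $\nabla f^\sharp$ is parabolically Lipschitz. On $y_n=0$ we have $f^\sharp=0$ and $\partial_nf^\sharp=f$.

Since $|\nabla'\zeta^\sharp|\le Cy_n$, the map $\Phi_t(y)=(y'+\zeta^\sharp(y,t),y_n)$ is uniformly bi-Lipschitz for small $y_n$. It fixes the boundary. The function
$$\tilde u(y,t)=e^{-\zeta_0^\sharp(y,t)}u(\Phi_t(y),t)$$
is a solution with leading matrix $\tilde a=D\Phi^{-1}(a\circ\Phi)D\Phi^{-T}$, which is parabolically Lipschitz. On $y_n=0$ we have $\tilde a^{jn}=a^{jn}-\zeta^ja^{nn}=0$ for $j<n$. There also $\tilde u=0$ in the Dirichlet case, and $\partial_n\tilde u=0$ in the Robin case.

Reflect $\tilde u$ oddly or evenly, respectively. Reflect the entries $\tilde a^{jn}=\tilde a^{nj}$, $j<n$, oddly and the others evenly. The result is a solution in a full ball, and $|\tilde u|+|\partial_n\tilde u|\le C|\mathcal Bu|$ on $\Gamma$.

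After a fixed rescaling, there is thus $r_1\in(0,1)$ with the following property. Every ball $B(x,r_1)$ lies in the unit ball of a chart in which Theorem 1 applies with uniform constants, and the chart lies in $B(x,1)$.

### Step 2. Chains, and part (a)

We now follow [AGN, §3.2]. Let $\{x_i\}$ be a maximal $r_1/4$-separated set and $W_i=B(x_i,r_1)$. For each fixed radius, the balls centred at the $x_i$ have bounded overlap. For $0<\delta\le\min(1,t)$, put
$$m_i=\sup_{W_i}|u(t)|,\qquad K_i=\sup_{B(x_i,R+5)\times[t-\delta/2,t]}|u|.$$
The interior estimate, bounded overlap and the energy inequality give
$$\|u(t)\|_2^2\le C\sum m_i^2,\qquad \sum K_i^2\le C\delta^{-n/2}\|u(t-\delta)\|_2^2.\tag{16}$$

If $\operatorname{dist}(x_i,x_j)\le R+1$, then $x_i$ and $x_j$ are joined by a chain of boundedly many net points, with steps at most $3r_1/4$. Consecutive balls overlap in volume at least $c>0$. Applying Theorem 1(a) to each overlap gives
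$$m_i\le e^{C_4/\delta}m_j^\theta K_i^{1-\theta}.\tag{17}$$
Here $\theta$ may be decreased freely, since $m_i,m_j\le K_i$.

Let $E$ be thick for $\mu$, and put $O_i=\int_{E\cap B(x_i,R)}|u(t)|\,d\mu$. For each $i$ there is $j$ as above with $\mu(E\cap B(x_i,R)\cap W_j)\ge c\gamma$. By Chebyshev's inequality, $|u(t)|\le CO_i$ on a subset carrying at least half of this measure. The growth bound on $\mu$ shows that this subset has $\mathcal H^d_\infty$ content at least $c'>0$. Theorem 1(a) and (17) give
$$m_i\le e^{C/\delta}O_i^\theta K_i^{1-\theta}$$
with a new $\theta$. Since $1\le p\le2$, we have $(\sum O_i^2)^{1/2}\le C\|u(t)\|_{L^p(E,\mu)}$. Hölder's inequality and (16) now prove (a).

### Step 3. A recursive inequality

Let $\mathrm{Obs}$ denote the norm on the right side of (b) or (c). We claim that there are $C,c>0$ and $\ell\ge1$ such that
$$\|u(t)\|_2\le e^{C/\tau}\,\mathrm{Obs}+e^{-c/\tau}\|u(t-\ell\tau)\|_2\tag{18}$$
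whenever $\tau$ is small, $\ell\tau\le t\le T$, and $|I\cap(t-\tau,t)|\ge\tau/2$.

In case (b), apply (a) at a time $t'\in I\cap(t-\tau,t)$ with $E=D_{t'}$. Young's inequality and the energy inequality give
$$\|u(t)\|_2\le e^{C/\tau}\|u(t')\|_{L^p(D_{t'},\mu)}+e^{-1/\tau}\|u(t-2\tau)\|_2.$$
Averaging over $t'$ gives (18).

In case (c), let $J_i=J\cap(B(x_i,R)\times(t-\tau,t))$ and $O_i=\int_{J_i}|\mathcal Bu|$. Since $|J_i|\ge\gamma\tau/2$, some $W_j$ with $\operatorname{dist}(x_i,x_j)\le R+1$ carries a part of $J_i$ of measure at least $c\tau$. Take $\delta=\ell\tau$ with $\ell$ large. Theorem 1(b), in the boundary chart containing $W_j$, gives
$$m_j\le e^{C/\tau}O_i+Ce^{-\kappa'/\tau}K_i,$$
with $\kappa'>0$ independent of $\ell$. Insert this in (17), using
$$m_j^\theta K_i^{1-\theta}\le\epsilon^{\theta-1}m_j+\epsilon^\theta K_i,\qquad \epsilon=e^{-\kappa'/\tau}.$$
If $\ell\ge2C_4/(\kappa'\theta)$, we obtain
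$$m_i\le e^{C/\tau}O_i+Ce^{-\kappa'\theta/(2\tau)}K_i.$$
Now (16) and $(\sum O_i^2)^{1/2}\le C\,\mathrm{Obs}$ give (18) for small $\tau$.

### Step 4. Telescoping

We finish as in [PW, AEWZ]. Let $t_*\in(0,T)$ be a density point of $I$. With the constants of (18), put
$$\varrho=\frac{2C}{2C+c},\qquad t_j=t_*+\delta\varrho^j,\qquad \tau_j=\frac{t_j-t_{j+1}}\ell.$$
Each $\tau_j$ is the same fixed fraction of $t_j-t_*$. So for small $\delta$, (18) applies to every pair $(t_j,\tau_j)$, $j\ge0$. Since $(2C+c)/\tau_j=2C/\tau_{j+1}$, it gives
$$e^{-2C/\tau_j}\|u(t_j)\|_2-e^{-2C/\tau_{j+1}}\|u(t_{j+1})\|_2\le e^{-C/\tau_j}\,\mathrm{Obs}.$$
Summing over $j$ yields $\|u(t_0)\|_2\le C'\,\mathrm{Obs}$. The energy inequality completes the proof of (b) and (c). ∎
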